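\documentclass{amsart}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ee}{\mathbf{e}}
\DeclareMathOperator{\df}{def}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Contractible loops in high-dimensional plaquette percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fill in each unit square of the grid $\Z^n$ independently with probability $c/2n$. We show that, as $n\to\infty$, loops become contractible at the same sharp threshold $c_*=3.907\ldots$ at which they become null-homologous. For $c<c_*$, a given $4$-cycle is with high probability not null-homologous. For $c>c_*$, a given cycle of length $\ell$ is contractible with probability tending to $\theta^\ell$, where $\theta>0.97$ is the largest root of $\theta=1-e^{-c\theta^3}$. In the Linial--Meshulam complex, the two corresponding thresholds differ by a factor of about $\sqrt n$.

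The null-homotopies are not embedded disks. They come from a growth process that starts in very rare, completely filled regions. To control it, we prove a conjecture of Morris on bootstrap percolation in a polluted environment.
\end{abstract}

\maketitle

\section{Introduction}

Regard $\Z^n$ as a cubical complex. Let $X(n,p)$ be the random $2$-dimensional subcomplex that has all the vertices and edges, and in which the unit squares are present, or \emph{open}, independently with probability $p$. This is the plaquette percolation of Aizenman, Chayes, Chayes, Fr\"ohlich and Russo \cite{ACCFR}. Its basic question is whether a given loop can be filled in by open squares. This may mean that the loop is null-homologous, as in \cite{AF,DKS,DS}, or that it is contractible. We are interested in the second meaning, when $n$ is large.

One dimension down, both meanings reduce to connectivity, and the answer is classical.

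\begin{theorem}[Kesten \cite{Kesten}, Gordon \cite{Gordon}]
The critical probability for bond percolation on $\Z^n$ is $(1+o(1))/2n$.
\end{theorem}

So the lattice behaves like a complete graph of the same degree. In dimension two, the mean-field model is the Linial--Meshulam complex $Y_2(n,p)$ \cite{LM}, and there the two meanings are far apart. Linial and Peled \cite{LP} showed that a positive fraction of the $3$-cycles becomes rationally null-homologous at $p\approx 2.754/n$. This is the emergence of the \emph{giant shadow}. Babson, Hoffman and Kahle \cite{BHK} showed that a typical $3$-cycle is not contractible until $p=n^{-1/2+o(1)}$, which is the scale at which it starts to bound an embedded disk \cite{LuP}.

Kahle, Paquette and Rold\'an \cite{KPR} studied the part $Q_2(n,p)$ of $X(n,p)$ that lies in the unit cube. They found that $H_1$ and $\pi_1$ vanish together, at $p=1/2$, when the last uncovered edge disappears. They asked about the regime in which $np$ is constant, including the giant shadow, and pointed to percolation on high-dimensional lattices as a further goal. In that regime uncovered edges are everywhere, and the complex is locally a tree, just as $Y_2(n,p)$ is. One would therefore expect homotopy to lag far behind homology. We show that on the lattice it does not lag at all.

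Let $\theta=\theta(c)$ be the largest root of $\theta=1-e^{-c\theta^3}$. Let $\lambda_*=3.593\ldots$ be the positive zero of
\[
\psi(\lambda)=\tfrac14\lambda(1-e^{-\lambda})-(1-e^{-\lambda}-\lambda e^{-\lambda}),
\]
and put $c_*=\lambda_*/(1-e^{-\lambda_*})^3=3.907\ldots$. We write w.h.p.\ for ``with probability tending to $1$ as $n\to\infty$''. A cycle in $\Z^m$ is viewed as a cycle in $\Z^n$ for all $n\ge m$.

\begin{theorem}\label{thm:main}
Let $X\sim X(n,c/2n)$, with $c$ fixed.
\begin{enumerate}[(i)]
\item If $c<c_*$, then w.h.p.\ a given $4$-cycle is not contractible in $X$.
\item If $c>c_*$ and $\gamma$ is a fixed simple cycle with $\ell$ edges, then
\[
\lim_{n\to\infty}\Pr[\gamma\text{ is contractible in }X]=\theta(c)^\ell .
\]
\end{enumerate}
Both statements remain true if ``contractible'' is replaced by ``null-homologous'', with coefficients in $\Z$ or in any field.
\end{theorem}

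The density of contractible $4$-cycles thus jumps from $0$ to $0.894\ldots$ at $c_*$. Above $c_*$, the limit obeys an exact perimeter law.

\begin{corollary}
For $c\ne c_*$, the probability that a given $4$-cycle is null-homologous but not contractible in $X(n,c/2n)$ tends to $0$.
\end{corollary}

The upper bounds in Theorem \ref{thm:main} are homological, and are what \cite{LP} would lead one to expect. The content of the theorem is the lower bound for contractibility. It cannot be obtained by finding embedded disks. Indeed, there are $e^{O(m)}$ ways to divide a quadrilateral into $m$ squares. To embed such a disk with a given boundary, one chooses a direction for each closed strip of squares. Each of these strips crosses at least four of the $2m-2$ interior edges. So a given $4$-cycle bounds an embedded disk with probability at most $\sum_{m\ge1}(Cp\sqrt n)^m$, which tends to $0$ whenever $p=o(n^{-1/2})$.

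The mechanism is instead nucleation. Somewhere in $\Z^n$ there are huge boxes in which every square is open, and simple connectivity spreads outward from them. On its way it meets empty regions, which are far more common than the filled boxes. This leads to \emph{polluted bootstrap percolation}, a model of Gravner and McDonald \cite{GM}. Each site of $\Z^n$ is polluted with probability $q$, and otherwise is initially occupied with probability $p$, independently. An unpolluted site becomes occupied once it has $r$ occupied neighbors. Morris \cite{Morris} conjectured that if $r<n$ and $q$ is small, then an infinite occupied cluster forms for every $p>0$. Gravner and Holroyd \cite{GH} proved this for $r=2$. We are not aware of a proof for any larger $r$.

\begin{theorem}\label{thm:morris}
For all $n>r\ge1$ there is a constant $C$ such that, for all $p>0$ and all $q$, the origin lies in an infinite connected set of eventually occupied sites with probability at least $1-Cq$.
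\end{theorem}

\subsection*{Discussion}

The proof uses the infinite volume of $\Z^n$ in an essential way. The cube has too few vertices to contain the seeds, and we expect that in $Q_2(n,c/n)$ a typical $4$-cycle is not contractible for any constant $c$. We also leave open the behavior at $c=c_*$, and the opposite order of limits, in which $n$ is fixed and the loop grows.

Several ideas come from elsewhere. Growth by nucleation on facets is from the work of Aizenman and Lebowitz \cite{AL} and Schonmann \cite{Sch}. In coding theory, spatial structure is known to let a local decoder reach the threshold of linear algebra; this is the threshold saturation of Kudekar, Richardson and Urbanke \cite{KRU}. Section \ref{sec:droplet} uses a smoothed form of Hajek's balanced loads \cite{Hajek,AS}. Sections \ref{sec:correct} and \ref{sec:move} are modeled on expander codes \cite{SS} and on agreement tests \cite{DSt}.

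\subsection*{Overview and organization}

Section \ref{sec:prelim} collects tools and proves the upper bounds in Theorem \ref{thm:main}. Section \ref{sec:boot} proves a general form of Theorem \ref{thm:morris}.

In Section \ref{sec:droplet} we construct a finite random graph $G$, the \emph{droplet}, which spans robustly more open squares than it has edges. A copy $G_x$ is attached to each $x\in\Z^n$. We call $x$ occupied if $G_x$ lifts to the universal cover of $X$ after a sparse set of edges is removed. Section \ref{sec:correct} shows that a sparse set of such errors can be made much sparser. Section \ref{sec:move} shows that the lifts of neighboring droplets can be glued, so that the occupied sites obey a bootstrap rule. We finish the proof in Section \ref{sec:final}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Sections and connections}

A \emph{connection} on a subgraph of $\Z^n$ assigns to each oriented edge an element $g(y,y')$ of some group, with $g(y',y)=g(y,y')^{-1}$. The \emph{holonomy} of a path is the product of $g$ along it. The connection is \emph{flat} on a square if the holonomy around the square is $1$. The \emph{errors} of $g$ are the edges with $g\neq1$. Note that a flat square cannot contain exactly one error. A function $h$ on the vertices defines the \emph{gauge transformation} $g^h(y,y')=h(y)^{-1}g(y,y')h(y')$.

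A \emph{section} $s$ is a choice of a lift $s(y)$ of every vertex to the universal cover of $X$. It defines a connection $g_s$ with values in the deck group: the lift of $(y,y')$ that starts at $s(y)$ ends at $g_s(y,y')s(y')$. This connection is flat on all open squares, and its gauge transformations also come from sections. The errors of $s$ are those of $g_s$. A loop that contains no error of $s$ lifts to a loop, so it is contractible.

\subsection{The local structure}

A random set of squares has \emph{density} $c$ if it contains each square independently with probability $c/2n$. We view a set $\omega$ of squares as a $4$-uniform hypergraph on the edges of $\Z^n$. For a set $A$ of edges, $\omega[A]$ consists of the squares of $\omega$ with all four edges in $A$. The \emph{$t$-neighborhood} of an edge is the part of $\omega$ reached from it by chains of at most $t$ squares, consecutive ones sharing an edge.

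An edge lies in $2n-2$ squares, and two edges lie in at most one common square. So a bounded exploration runs into an edge it has already seen with probability $O(1/n)$. Hence the $t$-neighborhoods of boundedly many distinct edges are asymptotically independent, and each converges in law to that of the Galton--Watson hypertree $T(c)$. In this tree an edge has $\mathrm{Poisson}(c)$ child squares, and a square has three child edges.

The \emph{deficiency} of a finite $4$-uniform hypergraph is $\df(\omega)=\max_A(|\omega[A]|-|A|)$. Put $\Psi(c)=0$ for $c\le c_*$, and $\Psi(c)=\psi(\lambda)$ with $\lambda=c\theta(c)^3$ for $c>c_*$. Differentiating gives $\Psi'(c)=\theta^4/4$, and therefore
\begin{equation}\label{eq:core}
c\Psi'(c)-\Psi(c)=1-e^{-\lambda}-\lambda e^{-\lambda}>0.87\qquad(c>c_*).
\end{equation}

\begin{theorem}[Bordenave, Lelarge and Salez {\cite[Corollary 4]{BLS}}]\label{thm:BLS}
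Suppose that a sequence of random finite $4$-uniform hypergraphs converges locally in law to $T(c)$, and that the mean degree tends to $c$. Then the expected deficiency per vertex tends to $\Psi(c)$.
\end{theorem}

In \cite{BLS} this is stated for the matching number of deterministic incidence graphs. The form above follows from K\"onig's theorem, applied to disjoint unions of many independent samples.

\subsection{The homological bounds}

A contractible loop is null-homologous over $\Z$, and hence over every field. So the next proposition gives all the upper bounds in Theorem \ref{thm:main}. The proof of (i) is a simple form of the cavity computation used for random linear equations in \cite{ACGM}.

\begin{proposition}\label{prop:hom}
Take coefficients in a field.
\begin{enumerate}[(i)]
\item If $c<c_*$, then w.h.p.\ a given $4$-cycle is not null-homologous.
\item A fixed simple cycle with $\ell$ edges is null-homologous with probability at most $\theta(c)^\ell+o(1)$.
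\end{enumerate}
\end{proposition}

\begin{proof}
(ii) The $t$-neighborhoods of the $\ell$ edges are w.h.p.\ disjoint trees. Suppose a chain fills the cycle. Then each root has a child square in the chain, each child edge of that square has one too, and so on to depth $t$. For one tree such a structure exists with probability $\theta_t+o(1)$, where $\theta_0=1$ and $\theta_{t+1}=1-e^{-c\theta_t^3}$. Finally $\theta_t\downarrow\theta(c)$.

(i) Let $s_n$ be the probability that the boundary of a square $\sigma$ can be filled without using $\sigma$. Take a box so large that most of its edges are at distance at least $n$ from its boundary, and that the same probability within the box, averaged over $\sigma$, is $s_n-o(1)$. Keep each edge of the box with probability $\rho$, and open each square with probability $q$. Let $\omega$ be the set of open squares whose four edges are kept. Let $f(\rho,q)$ be the expected dimension of the space of $2$-cycles on $\omega$, and let $Y$ be the union of their supports.

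Deleting a square lowers the dimension by one if the square is in $Y$, and otherwise does not change it. Deleting an edge that lies in $j\ge1$ squares of $Y$ lowers it by at most $j-1$, because the coefficients of a cycle on these squares satisfy a linear relation. Let $A$ be the set of edges of $Y$. Russo's formula gives $q\,\partial_qf=\E|Y|$ and $\rho\,\partial_\rho f\le\E(4|Y|-|A|)$. So along the curve $q=c\rho^{-3}/2n$,
\[
\rho\,\frac{df}{d\rho}\le\E(|Y|-|A|)\le\E\df(\omega).
\]
Divide by the number of edges of the box. Then both $f$ and the right side are at most $c\rho/4$. For fixed $\rho$ the hypergraph $\omega$ on the kept edges converges to $T(c)$, so the right side tends to $0$ by Theorem \ref{thm:BLS}. Integrating over $[\rho_0,1]$ and letting $\rho_0\to0$, we get $f(1,c/2n)\to0$ for every $c<c_*$. Since $\partial_qf(1,q)$ is increasing in $q$, for $c<c'<c_*$ we have $f(1,c'/2n)\ge(c'-c)s_n/4-o(1)$. Hence $s_n\to0$.
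\end{proof}

\subsection{Two large deviation estimates}

An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $e^{-\Omega(n^{3/2})}$. Our bounds of this kind are uniform, so they survive a union bound over $e^{O(n)}$ events. The first is the inequality of Grimmett and Piza \cite{GP}.

\begin{lemma}\label{lem:GP}
Let $\omega$ be a subset of a finite set, with elements included independently, and let $\mathcal C$ be an increasing event. Suppose that with probability at least $1/2$, $\omega$ lies in $\mathcal C$ after the deletion of any $j$ or fewer elements. If all inclusion probabilities are multiplied by $1+s$, then $\mathcal C$ fails with probability at most $(1+s)^{-j/2}$.
\end{lemma}

\begin{proof}
We may assume that the complement $\mathcal B$ of $\mathcal C$ is nonempty. Let $D$ be the least number of deletions that takes $\omega$ into $\mathcal B$, and multiply the probabilities by $e^x$. Since $|\omega|-D$ is increasing, Harris's inequality gives
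\[
-\tfrac{d}{dx}\Pr[\mathcal B]\ge-\operatorname{Cov}(|\omega|,\one_{\mathcal B})\ge-\operatorname{Cov}(D,\one_{\mathcal B})=\E D\cdot\Pr[\mathcal B].
\]
Now integrate, using $\E D\ge j/2$ for $x\ge0$.
\end{proof}

Call a probability measure $\nu$ on edges \emph{spread} if $\nu(B)\le 1/n+|B|/n^2$ for every set $B$. Any random edge, translated by two independent simple random walk steps, has a spread law.

\begin{lemma}\label{lem:sample}
Fix $c,m,t$ and $\epsilon>0$, and let $\omega$ have density $c$. Let $(e_1,\dots,e_m)$ be a random tuple of edges, independent of $\omega$, with spread marginals. Let $\Phi\in[0,1]$ be a function of these edges and their $t$-neighborhoods. Then w.o.p.\ $|\E[\Phi\mid\omega]-\E\Phi|\le\epsilon$.
\end{lemma}

\begin{proof}
Take $\lceil n^{3/2}\rceil$ independent copies of the tuple, and explore their neighborhoods in turn, one square at a time. Abort an exploration if it sees more than $K$ edges, or an edge seen by an earlier exploration. Given the past, it can be coupled with an exploration of a fresh copy of $\omega$, so that the two agree unless the fresh one is aborted. Only $O(n^{3/2})$ edges have been seen. The expected number of edges whose fresh neighborhood contains one of them is also $O(n^{3/2})$. As the marginals are spread, the fresh exploration is aborted with probability less than $\epsilon/3$ when $K$ and $n$ are large.

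Bound $\Phi$ by $0$ and by $1$ on aborted explorations. By Azuma's inequality, the sample mean of $\Phi$ is w.o.p.\ within $2\epsilon/3$ of $\E\Phi$. By Hoeffding's inequality given $\omega$, it is w.o.p.\ within $\epsilon/3$ of $\E[\Phi\mid\omega]$.
\end{proof}

\section{Growth in a polluted environment}\label{sec:boot}

Let $v_1,\dots,v_m$ be nonzero vectors in $\{0,\pm1\}^n$. Suppose they are divided into groups of size at most $k$, so that vectors in different groups have disjoint supports. In this section distances are in $\ell^\infty$, and connectivity refers to the steps $\pm v_i$.

\begin{definition}
Let $I,P\subset\Z^n$. We say $I$ is \emph{$r$-closed off $P$} if it contains every $x\notin P$ for which $\{x+v_i,x-v_i\}$ meets $I$ for at least $r$ indices $i$.
\end{definition}

A random set is \emph{$R$-dependent} if its restrictions to sets at distance more than $R$ are independent. A \emph{seed process} is a stationary random set that is $R'$-dependent for some $R'$ and contains any given finite set with positive probability.

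\begin{theorem}\label{thm:boot}
For all $k$ and $R$ there is a constant $K$ with the following property. Let $1\le r\le m-k^2$. Let $P$ be $R$-dependent, with $\Pr[x\in P]\le q$ for all $x$. Let $Z_1,\dots,Z_r$ be seed processes, independent of each other and of $P$. Suppose that $I$ contains $(Z_1\cup\dots\cup Z_r)\setminus P$ and is $r$-closed off $P$. Then with probability at least $1-K^nq$, the origin lies in an infinite connected subset of $I$.
\end{theorem}

Theorem \ref{thm:morris} is the case in which $k=1$ and the $v_i$ are the unit vectors $\ee_i$. The plan is to show that the rule reproduces itself on blocks, and that on very large blocks the seeds can replace one of the $r$ neighbors.

\subsection{Renormalization}

We may assume $R\ge7k$. Put $b=10R$ and $K=2(5kb)^2$, and assume $q\le K^{-n}$. The \emph{block} of $x\in\Z^n$ is
\[
B(x)=bx+\Bigl\{\sum a_iv_i: a_i\in\{0,\dots,b-1\}\Bigr\}\subset bx+[-kb,kb]^n .
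\]
Let $P_0=P$. Put $x\in P_{\ell+1}$ if $P_\ell\cap(bx+[-2kb,2kb]^n)$ has diameter more than $R$. The event $x\in P_\ell$ depends only on $P$ within distance $3kb^\ell$ of $b^\ell x$, so $P_\ell$ is $R$-dependent. Hence $q_\ell=\sup_x\Pr[x\in P_\ell]$ satisfies $q_{\ell+1}\le(5kb)^{2n}q_\ell^2\le q_\ell/2$.

Let $H_\ell\supset P_\ell$ be the union, over $z\in P_\ell$, of the bounding boxes of the sets $P_\ell\cap(z+[-R,R]^n)$. If $x\notin P_{\ell+1}$, then within distance $2$ of $B(x)$ the set $H_\ell$ agrees with a single box of diameter at most $R$, possibly empty. Define
\[
I_0=I,\qquad I_{\ell+1}=\{x\notin P_{\ell+1}: B(x)\subset I_\ell\cup H_\ell\}.
\]

Let $F$ be a set of the vectors $v_i$ from distinct groups. Fixing the \emph{offset} $(a_i)_{v_i\notin F}$ gives a \emph{slice} $\Sigma$ of $B(x)$, which is an isometric copy of the grid $\{0,\dots,b-1\}^F$. Let $\Sigma^\circ$ be the set of its points at distance at least $2$ from $H_\ell$. If $x\notin P_{\ell+1}$, then the \emph{hole} $\Sigma\setminus\Sigma^\circ$ is a box in this grid, with at most $R+3$ points on a side.

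Let $D$ be a set of vectors $\pm v_i$ with distinct indices and with $v_i\notin F$. Call $\Sigma$ \emph{supported} if $\Sigma-v\subset I_\ell\cup H_\ell$ for all $v\in D$. Order the offsets so that translation by any $v\in D$ moves a slice forward. We use the following observation twice.
\begin{enumerate}
\item[$(*)$] If $x-v\in I_{\ell+1}$ for all $v\in D$, and all slices of $B(x)$ before $\Sigma$ lie in $I_\ell\cup H_\ell$, then $\Sigma$ is supported.
\end{enumerate}

\begin{lemma}\label{lem:patch}
Suppose $I_\ell$ is $r$-closed off $P_\ell$, $x\notin P_{\ell+1}$, and $|D|+|F|\ge r+k$. If a slice $\Sigma$ of $B(x)$ is supported and $\Sigma^\circ\subset I_\ell$, then $\Sigma\subset I_\ell\cup H_\ell$.
\end{lemma}

\begin{proof}
Give each $v\in F$ a sign so that the hole, translated by $-v$, stays in $\Sigma$. Go through the hole so that $y-v$ comes before $y$. Let $y\notin H_\ell$ be the current point. By induction $y-v\in I_\ell\cup H_\ell$ for all $v\in D\cup F$. Some coordinate of $y$ is outside the range of the box that represents $H_\ell$, and at most $k$ of the vectors change that coordinate. So at least $r$ of the points $y-v$ are in $I_\ell$, and $y\in I_\ell$.
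\end{proof}

\begin{lemma}\label{lem:closed}
For every $\ell$, the set $I_\ell$ is $r$-closed off $P_\ell$.
\end{lemma}

\begin{proof}
Assume this for $\ell$. Let $x\notin P_{\ell+1}$ and $x-v\in I_{\ell+1}$ for all $v\in D$, where $|D|=r$. Since $m-r\ge k^2$, we can choose $F$ with $|F|=k$. Take the slices of $B(x)$ in order. Each is supported by $(*)$, so every point of $\Sigma^\circ$ has $r$ neighbors in $I_\ell$, and Lemma \ref{lem:patch} applies.
\end{proof}

\subsection{Nucleation}

Now let $|F|=k+1$. A \emph{terrace of level $\ell$} is a finite nonempty subset of $\Z^n\setminus P_\ell$ that is connected by the steps $\pm v$, $v\in F$. Given a terrace $\mathcal T$ of level $\ell+1$ and an offset, take the union of the sets $\Sigma^\circ$ with this offset in the blocks $B(x)$, $x\in\mathcal T$. We call it a \emph{child} of $\mathcal T$.

A child is a terrace of level $\ell$ with at least $2|\mathcal T|$ points. Indeed, each $\Sigma^\circ$ is connected because $|F|\ge2$, and two holes cannot cover the interface between adjacent slices because $b>2(R+3)$. Call a terrace \emph{seeded} if all its descendants of level $0$ meet $Z_r$.

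\begin{lemma}\label{lem:terrace}
Let $|D|=r-1$. If $\mathcal T$ is a seeded terrace of level $\ell$ and $\mathcal T-v\subset I_\ell$ for all $v\in D$, then $\mathcal T\subset I_\ell$.
\end{lemma}

\begin{proof}
At level $0$, each point needs just one more neighbor, so $I$ spreads through $\mathcal T$ from the seed. At level $\ell+1$, take the offsets in order. By $(*)$, the slices with the current offset are supported. So the corresponding child $\mathcal T'$ satisfies $\mathcal T'-v\subset I_\ell$ for all $v\in D$. By induction $\mathcal T'\subset I_\ell$, and Lemma \ref{lem:patch} completes these slices.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:boot}]
Let $P_\ell'$ consist of $P_\ell$ and the points $x$ for which the terrace $\{x\}$ of level $\ell$ is not seeded for some $F$. For every $D$ of size $r-1$ there is a choice of $F$, since $m-r+1>k^2$. So by Lemma \ref{lem:terrace}, $I_\ell$ is $(r-1)$-closed off $P'_\ell$.

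Over all $F$, the terrace $\{x\}$ has at most $2^mb^{m\ell}$ descendants of level $0$. They are determined by $P$, and each has at least $2^\ell$ points, so each misses $Z_r$ with probability $e^{-\Omega(2^\ell)}$. Thus $\sup_x\Pr[x\in P_\ell']\to0$ as $\ell\to\infty$. The event $x\in P'_\ell$ depends on $P$ and $Z_r$ within distance $3kb^\ell$ of $b^\ell x$, so $P_\ell'$ is $R$-dependent for large $\ell$.

We claim that $\Pr[0\in I_\ell]\to1$. For $r=1$ this is clear, since $I_\ell$ contains the complement of $P_\ell'$. For $r>1$ and $i<r$, put $Z_{i,0}=Z_i$ and $Z_{i,\ell+1}=\{x:B(x)\subset Z_{i,\ell}\}$. The sets $Z_{i,\ell}$ are seed processes, independent of each other and of $P_\ell'$, and $Z_{i,\ell}\setminus P_\ell\subset I_\ell$. So the claim follows from the theorem for $r-1$.

With probability at least $1-\sum_\ell(2R+3)^nq_\ell\ge1-K^nq$, the origin is at distance at least $2$ from every $H_\ell$. Suppose this holds and $0\in I_\ell$. Then the descendant of $\{0\}$ with all offsets zero is a connected subset of $I$ that contains $0$ and has at least $2^\ell$ points. Almost surely $0\in I_\ell$ for infinitely many $\ell$.
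\end{proof}

\section{The droplet}\label{sec:droplet}

We want a finite piece of $\Z^n$ that looks almost like the whole lattice, but has only boundedly many edges up to symmetry. For $y\in\{0,\dots,M\}^n$, define the \emph{type} $\tau(y)\in\Z^M$ by
\[
\tau_i(y)=\#\{j:y_j\ge i\}-\Bigl\lfloor\frac{(M+1-i)n}{M+1}\Bigr\rfloor,\qquad 1\le i\le M.
\]
Raising a coordinate from $i-1$ to $i$ adds $\ee_i$ to the type. So $\tau$ maps edges to edges, and we call the image of an edge its type. The \emph{class} of a step is the change $\pm\ee_i$ that it makes in the type.

We only use types in a bounded set. There, each value $0,\dots,M$ is taken by $n/(M+1)+O(1)$ coordinates, and so this is also the number of steps of each class. The edges of one type form a single orbit under permutations of the coordinates, and these orbits have asymptotically equal sizes.

For a finite set $S$ of edges of $\Z^M$, let $\cL(S)$ be the graph formed by the edges with type in $S$. Neighborhoods in $\cL(S)$ converge to multitype Galton--Watson hypertrees. These limits do not change when $S$ is translated or its axes are permuted.

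At a vertex $z$ of $S$, consider the classes $\xi$ with $(z,z+\xi)\in S$. Call two of them, possibly equal, \emph{adjacent} if $(z+\xi,z+\xi+\xi')$ and $(z+\xi',z+\xi+\xi')$ are also in $S$. This means that two perpendicular steps of these classes span a square in $\cL(S)$. Call $S$ \emph{solid} if it is connected and, at each vertex, any two classes are joined by a walk of positive length in the adjacency relation.

A \emph{local rule} selects a set $G$ of edges as an increasing function of a set $\omega_1$ of squares. Whether $e\in G$ may depend only on the $t$-neighborhood of $e$ within $[0,M]^n$, seen as an abstract hypergraph labeled by types. The rule and its depth $t$ do not depend on $n$.

\begin{proposition}\label{prop:droplet}
Let $\omega_1$ have density $c_1$, let $c_1M/(M+1)>c_*$, and let $L_0\ge1$. There are $\beta,\mu\in(0,1)$ and a solid set $S$, containing all edges of $[-L_0,L_0]^M$, with the following property. Write $\cL=\cL(S)$, and let $N$ be its number of edges. For every $\epsilon>0$ there is a local rule $G\subset\cL$ such that for large $n$:
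\begin{enumerate}[(a)]
\item $\Pr[e\in G]\ge\mu$ for all $e\in\cL$, and $\Pr[e\in G]\ge3/4$ if $e$ has type in $[-L_0,L_0]^M$;
\item there is a random variable $Z\ge0$ with $\E Z\le\epsilon N$ such that every $B\subset G$ meets at least $(1+2\beta)|B|-Z$ squares of $\omega_1[G]$.
\end{enumerate}
\end{proposition}

Here and below, a square \emph{meets} a set of edges if it contains one of them.

\begin{lemma}\label{lem:load}
For every finite $S$ and all $\beta,\epsilon>0$, there are $\chi\in[1+2\beta,1+3\beta]$ and a local rule $G\subset\cL(S)$ such that for large $n$,
\[
\E\bigl(|\omega_1[G]|-\chi|G|\bigr)\ge\E\max_{A\subset\cL(S)}\bigl(|\omega_1[A]|-\chi|A|\bigr)-\epsilon|\cL(S)|.
\]
\end{lemma}

\begin{proof}
Work in the hypergraph $\omega_1[\cL(S)]$. Given a real function $u$ on the edges, let each square $\sigma$ send the amount $e^{-Ku_e}/\sum_{f\in\sigma}e^{-Ku_f}$ to each of its edges $e$. Let $\ell_e(u)$ be the total that $e$ receives. It decreases in $u_e$, and increases in the other $u_f$ and in $\omega_1$. Put $u^0=0$. Let $u^{t+1}_e$ be the solution $u_e$ of $u_e=\ell_e(u)$, with the other values held at $u^t$.

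Then $u^t_e\in[0,\deg e]$ is local, and increases in $t$ and in $\omega_1$. Also
\[
|\ell_e(u^t)-u^t_e|\le(1+K\deg e)(u^{t+1}_e-u^t_e),
\]
and on the limiting trees the mean of the right side tends to $0$ as $t\to\infty$. Put $u=u^t$, $\ell_e=\ell_e(u)$ and $G=\{e:u_e>\chi\}$. For every $A$,
\begin{align*}
|\omega_1[A]|-\chi|A|&\le\sum_{e\in A}(\ell_e-\chi)\le\sum_{e\in G}(\ell_e-\chi)+\sum_e|\ell_e-u_e|\\
&\le|\omega_1[G]|-\chi|G|+\sum_{e\in G}e^{-K(u_e-\chi)}\deg e+\sum_e|\ell_e-u_e|.
\end{align*}
Averaged over $\chi$, the first sum in the last line is at most $\sum_e\deg e/(K\beta)$. So it suffices to choose $K$ large, then $t$ large, and then $\chi$, using the limiting trees.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:droplet}]
Let $c_2=c_1M/(M+1)$. By \eqref{eq:core}, we can choose a small $s>0$ and then a small $\beta>0$ so that
\[
(1-s)\Psi(c_2)-\Psi((1-s)c_2)-6\beta\ge0.8s .
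\]
Let $S_L$ be the set of edges of $[0,L]^M$. As $n\to\infty$ and then $L\to\infty$, the hypergraph $\omega_1[\cL(S_L)]$ converges to $T(c_2)$. If each square is kept with probability $1-s$, it converges to $T((1-s)c_2)$. Fix $L$ so that, for large $n$, both expected deficiencies per edge are within $\beta$ of the values in Theorem \ref{thm:BLS}.

Apply Lemma \ref{lem:load} to $S_L$ with $\epsilon\le\beta$. Let $f$ and $a$ be the means of $|\omega_1[G]|$ and $|G|$, divided by $|\cL(S_L)|$. Then
\[
f-a\ge\Psi(c_2)-5\beta,\qquad(1-s)f-a\le\Psi((1-s)c_2)+\beta,
\]
and so $a\ge0.8$. Taking $A=G\setminus B$ in the lemma shows that $G$ satisfies (b).

Each type has a limiting density in $G$ as $n\to\infty$. Let $\epsilon\to0$ along a sequence on which all these densities converge. Among the types whose limit is positive, let $S_0$ be a connected component that contains a type with limit at least $0.8$. Restrict $G$ to the types in $S_0$. A square of $\omega_1[G]$ that meets the restriction, but does not lie in it, contains an edge of $G$ whose type has limit $0$. By Cauchy--Schwarz, the expected number of such squares per edge tends to $0$ with $\epsilon$. So the restricted rules still satisfy (b) with arbitrarily small $\epsilon$. The same holds for their images under translations and permutations of the axes of $\Z^M$.

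Translate $S_0$ so that $0$ is one of its vertices. Let $S_1\subset[-L,L]^M$ be the union of its images under permutations of the axes. Let $S$ be the union of the translates $S_1+z$ with $\|z\|_\infty\le L+L_0+3$, and let $G$ be the union of the corresponding rules $G^1,G^2,\dots$. Then (a) holds. For (b), let $B_i$ be the set of edges of $B$ that lie in $G^i$ and in no earlier $G^j$. The squares of $\omega_1[G^i]$ that meet $B_i$ form disjoint families, so the bounds add.

It remains to check that $S$ is solid. It is connected, since $S_1$ is connected and shares a vertex with each $S_1+\ee_i$. At a vertex $z$, call the class $-\ee_i$ \emph{inward} if $z_i\ge0$, and $\ee_i$ inward if $z_i<0$. An edge of $S$ at $z$ stays in $S$ when it is translated by an inward class. Hence any two inward classes at $z$, equal or not, are adjacent. If $\xi$ is a class at $z$ that is not inward, then $-\xi$ is an inward class at $z$, and it is adjacent to $\xi$.
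\end{proof}

\section{Correcting sparse errors}\label{sec:correct}

Fix the data of Proposition \ref{prop:droplet}. Let $\omega_2$ be independent of $\omega_1$, with density $u>0$, and put $\omega_{12}=\omega_1\cup\omega_2$. Fix $c>c_1+u$. From now on, $C$ denotes a constant that may depend on $c,c_1,u,M,S,\beta,\mu$. It does not depend on $\epsilon$, on the rule $G$, or on $n$, which is always taken large.

\subsection{Sparse sets}

Let $W$ be the operator that averages a function on $\Z^n$ over the $2n$ neighbors.

\begin{definition}
A set $Y$ of vertices is \emph{$\eta$-sparse} if $W^4\one_Y\le\eta$ everywhere, and \emph{strongly $\eta$-sparse} if $W^2\one_Y\le\eta$ everywhere. A set of edges is (strongly) $\eta$-sparse if, for each direction, the set of lower endpoints of its edges in that direction is (strongly) $\eta$-sparse.
\end{definition}

A strongly $\eta$-sparse set is $\eta$-sparse. The goal of this section is the following.

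\begin{proposition}\label{prop:correct}
There is an $\eta_0>0$ with the following property. Let $\eta>0$, take the rule $G$ with $\epsilon$ small enough, and then take $s>0$ small enough. Multiply the densities of $\omega_1$ and $\omega_2$ by $1+s$. Then w.o.p., every connection on $\cL$ that is flat on $\omega_{12}[\cL]$, and whose errors in $G$ are $\eta_0$-sparse, has a gauge transformation whose errors in $G$ are strongly $\eta$-sparse.
\end{proposition}

Let $E_0$ be a set of edges and $H_0$ a set of vertices. Call $(E_0,H_0)$ \emph{$\zeta$-admissible} if both sets are $\zeta^4$-sparse, and every vertex outside $H_0$ lies on at most $\zeta n$ edges of $E_0$ and has at most $\zeta n$ neighbors in $H_0$.

\begin{lemma}\label{lem:sparse}\leavevmode
\begin{enumerate}[(a)]
\item If a set $E$ of edges is (strongly) $\eta$-sparse and $f$ is any random edge, then $\{y:\Pr[y+f\in E]\ge\zeta\}$ is (strongly) $\eta/\zeta$-sparse.
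\item If a finite set $Y$ of vertices is $\zeta^4$-sparse, then $\|W\one_Y\|_2\le\zeta|Y|^{1/2}$.
\item For every $\zeta>0$ there is an $\eta_0>0$ such that every $\eta_0$-sparse set $E_0$ of edges is part of a $\zeta$-admissible pair.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is Markov's inequality, since $W$ commutes with translations. For (b), Cauchy--Schwarz gives $\|W\one_Y\|_2^4\le|Y|\,\langle\one_Y,W^4\one_Y\rangle\le\zeta^4|Y|^2$.

For (c), let $Y$ be the set of vertices on more than $\zeta n$ edges of $E_0$. It is $2\eta_0/\zeta$-sparse by (a). Put $f=\sum_{i=0}^3(4/\zeta)^iW^i\one_Y$ and $H_0=\{f\ge1\}\supset Y$. Then $W^4\one_{H_0}=O_\zeta(\eta_0)$. Also $W\one_{H_0}\le Wf\le\zeta f/4+O_\zeta(\eta_0)$, which is at most $\zeta/2$ outside $H_0$.
\end{proof}

Put $\mu_1=\frac14(\mu/(2M+2))^4$. Call an edge of $\cL$ \emph{poor} if a random square containing it has its other three edges in $G$ with probability less than $\mu_1$. Call a vertex of $\cL$ \emph{poor} if a random walk of four steps from it stays in $G$ with probability less than $\mu_1$.

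\begin{lemma}\label{lem:poor}
Let $\eta>0$, and let $\omega_1$ have any fixed density at least $c_1$. Then w.o.p.\ the poor edges and the poor vertices are strongly $\eta$-sparse.
\end{lemma}

\begin{proof}
Translate a fixed edge or vertex by two random steps, and run $m$ independent trials (random squares or walks) from the result. Let $\Phi$ indicate that the result is in $\cL$ and that fewer than $2\mu_1m$ trials succeed. Since $S$ is solid, each trial from $\cL$ succeeds with probability at least $4\mu_1-o(1)$. The trials are asymptotically independent, so $\E\Phi\le\eta/4$ for large $m$. By Lemma \ref{lem:sample}, w.o.p.\ $\E[\Phi\mid\omega_1]\le\eta/2$. Given $\omega_1$ and a poor result, $\Phi=1$ with probability at least $1/2$. Now take a union bound over the $e^{O(n)}$ starting places near $\cL$.
\end{proof}

\subsection{Stage 1: sparse sets span few squares}

Let $H$ be a set of vertices of $\cL$, and $E$ a set of edges of $\cL$ with no endpoint in $H$. Call the elements of $H\cup E$ \emph{nodes}. Fix $\kappa,\lambda,\zeta\in(0,1)$. A square is \emph{joining} if it contains two nodes that are not a pair of edges meeting at a vertex of $E$-degree more than $\zeta n$.

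\begin{definition}
A \emph{$(\kappa,\lambda,\zeta)$-knot} is a nonempty set $J\subset\omega_{12}[\cL]$ of joining squares, for some $\zeta^4$-sparse sets $H$ and $E$, that connects all the nodes and satisfies
\begin{equation}\label{eq:knot}
|J|-|E|-|H|\ge\kappa\bigl(|E|+\lambda n|H|\bigr).
\end{equation}
\end{definition}

\begin{lemma}\label{lem:knot}
For all $\kappa,\lambda$ there is a $\zeta<\lambda$ such that the $(\kappa,\lambda,\zeta)$-knots can all be destroyed by deleting a set of squares of expected size $o(N)$.
\end{lemma}

\begin{proof}
Put $w=|E|+n|H|$ and $w'=|E|+\lambda n|H|\ge\lambda w$. We first count the joining squares in $\Z^n$, using Lemma \ref{lem:sparse}(b). At most $2\zeta n|E|$ contain two parallel edges of $E$. At most $\zeta n|E|$ contain two edges of $E$ that meet at a vertex of low degree. At most $8\zeta n^2|H|$ contain two vertices of $H$. The number that contain a vertex of $H$ and an edge of $E$ is at most
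\[
2n\langle W\one_H,\deg_E\rangle\le2n\,\zeta|H|^{1/2}(4n|E|)^{1/2}\le2\zeta nw .
\]
So there are at most $10\zeta nw$ joining squares.

Given a knot, start at one node and scan the squares that contain the nodes found so far, in a fixed manner. Select a square if it is in $J$ and contains a new node, and record which of its eight vertices and edges are nodes. This scans at most $2nw$ squares, selects fewer than $|E|+|H|\le w'$ of them, and finds all the nodes. By \eqref{eq:knot} we can select $\lceil\kappa w'\rceil$ more squares of $J$. For a given first node and given $|E|$ and $|H|$, the expected number of such selections is at most
\[
\sum_{j\le w'}\binom{2nw}{j}\Bigl(\frac{2^8c}{2n}\Bigr)^j\cdot\frac{(5c\zeta w)^{\lceil\kappa w'\rceil}}{\lceil\kappa w'\rceil!}
\le\Bigl(\frac{2^8ec}{\lambda}\Bigr)^{w'}\Bigl(\frac{5ec\zeta}{\kappa\lambda}\Bigr)^{\kappa w'}\le e^{-w'},
\]
if $\zeta$ is small. When $w'$ is bounded, $H$ is empty and there are only $O(1)$ joining squares, so this expectation is $O(1/n)$. There are $O(N)$ first nodes, and a selection has at most $3w'$ squares. Delete all squares of all selections.
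\end{proof}

\subsection{Stage 2: pruning the droplet}

Let $A$ be a set of edges and $F$ a set of squares with all edges in $A$. The \emph{link} of a vertex $y$ in $(A,F)$ is the graph whose vertices are the edges of $A$ at $y$ and whose edges are the squares of $F$ at $y$. Let $A^\circ$ be the set of edges of $A$ whose endpoints both have connected links.

\begin{lemma}\label{lem:prune}
There is an $\alpha\in(0,1)$, not depending on $\epsilon$, with the following property. Let $F_0$ be a random set of squares with $\E|F_0|=o(N)$. Then there are $A\subset G$ and $F\subset\omega_{12}[A]\setminus F_0$ such that:
\begin{enumerate}[(i)]
\item every $B\subset A$ meets at least $(1+\beta)|B|$ squares of $F$;
\item in each component of each link, every set $Y$ with at most half of the vertices has at least $\alpha|Y|$ boundary edges;
\item $\E|G\setminus A^\circ|\le C\epsilon N$.
\end{enumerate}
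\end{lemma}

\begin{proof}
The link of a vertex in $\omega_{12}$ is contained in an Erd\H os--R\'enyi graph $G(2n,c/2n)$. By the usual first moment bound, there is a $\delta>0$ such that w.h.p.\ no $j\le\delta n$ of its vertices span more than $(1+\beta/2)j$ edges. Call the vertices of $\cL$ where this fails \emph{crowded}, and add all open squares at them to $F_0$. We still have $\E|F_0|=o(N)$.

A \emph{balanced cut} at $y$ is a partition of the edges of $G$ at $y$ into two parts of size at least $\delta n$. Call $y$ \emph{typical} if every balanced cut at $y$ is crossed by more than $2\delta_1n$ squares of $\omega_{12}[G]$. We claim that for a small $\delta_1>0$, not depending on $\epsilon$, the expected number of atypical vertices is at most $C\epsilon N/n$.

Take two adjacent classes at $y$. Consider the $0$--$1$ matrix, indexed by pairs of steps in these classes, that records whether the two far edges of the square they span are in $G$. Distinct edges are asymptotically independent. So after centering, the fourth powers of the singular values have expected sum $o(n^4)$, and w.h.p.\ the centered matrix has norm $o(n)$. Similarly, w.h.p.\ each class has at least $n/C$ edges of $G$ at $y$. Since $S$ is solid, for every balanced cut there are then two adjacent classes, one with $n/C$ edges in the first part and one with $n/C$ edges in the second. Hence w.h.p.\ every balanced cut is crossed by at least $n^2/C$ squares with all edges in $G$. Given such an $\omega_1$, and for small $\delta_1$, a given cut is crossed by at most $2\delta_1n$ squares of $\omega_2[G]$ with probability at most $e^{-n/C}$.

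Next consider the links in $(G,\omega_1[G])$. Let $B$ be the union of the link components of size at most $\delta n$, over all uncrowded vertices of one parity. It meets at most $(1+\beta/2)|B|$ squares, so $|B|\le Z/\beta$ by Proposition \ref{prop:droplet}(b). So for fixed $\delta_1$, all but $C\epsilon N/n$ vertices in expectation have a link with at most $\delta_1n$ components and at most $2cn$ edges. Such a link has at most $2^{\delta_1n}\sum_{j\le2\delta_1n}\binom{2cn}{j}$ cuts with at most $2\delta_1n$ crossing edges. For small $\delta_1$, a union bound over these cuts proves the claim.

Put $\alpha=\beta\delta\delta_1/100$. Start from $A=G$ and $F=\omega_{12}[G]\setminus F_0$, and apply the following moves for as long as possible.
\begin{enumerate}[(1)]
\item If $B\subset A$ meets fewer than $(1+\beta)|B|$ squares of $F$, delete $B$ and these squares.
\item If a component of a link splits into two parts of size at least $\delta n$ that are joined by fewer than $\alpha n$ squares, delete these squares.
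\end{enumerate}
At the end (i) holds, and (ii) holds when $|Y|\ge\delta n$. A smaller set $Y$ meets at least $(1+\beta)|Y|$ squares, of which at most $(1+\beta/2)|Y|$ are internal to it. This proves (ii), and shows that every link component has at least $\delta n$ vertices.

Let $D$ be the total number of squares of $\omega_{12}[G]$ that are lost, $D_2$ the number deleted by move (2), and $b=|G\setminus A|$. By Proposition \ref{prop:droplet}(b),
\[
(1+2\beta)b-Z\le D\le|F_0|+(1+\beta)b+D_2 .
\]
Hence both $b$ and $D$ are at most $3(|F_0|+Z+D_2)/\beta$. Call a vertex \emph{damaged} if it is atypical or loses more than $\delta_1n$ squares. Move (2) is only applied at damaged vertices, and only damaged vertices can end with a disconnected link. The move is applied at most $2/\delta$ times at a vertex, since each application increases the number of disjoint parts of size at least $\delta n$ that have been produced there. If there are $a$ atypical vertices, then
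\[
D_2\le\frac{2\alpha n}{\delta}\Bigl(a+\frac{4D}{\delta_1n}\Bigr)\le na+\tfrac14(|F_0|+Z+D_2).
\]
So $D_2$, $D$ and $b$ have mean at most $C\epsilon N$, and so does the number of edges at damaged vertices. This gives (iii).
\end{proof}

\subsection{Stage 3: decoding}

Put $\kappa=\alpha\beta/400$, $T=\lceil1/\kappa\rceil$ and $\zeta_0=\mu_1/5$. For $i<T$, let $\zeta_{i+1}$ be given by Lemma \ref{lem:knot} with $\lambda=\zeta_i$. Put $\zeta=\zeta_T/2$, and let $\eta_0$ be given by Lemma \ref{lem:sparse}(c). None of these constants depends on $\epsilon$.

\begin{lemma}\label{lem:few}
Suppose $(A,F)$ satisfies (i) and (ii) of Lemma \ref{lem:prune}, and $F$ contains no $(\kappa,\zeta_i,\zeta_{i+1})$-knot with $i<T$. Let $(E_0,H_0)$ be $\zeta$-admissible. Let $g$ be a connection on $A$, with errors in $E_0$, that is flat on all but $V$ squares of $F$. Then there is an $h$, equal to $1$ outside $H_0$, such that $g^h$ has at most $V/\kappa$ errors in $A^\circ$.
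\end{lemma}

\begin{proof}
At each vertex of $H_0$, allow $h$ to take a separate value on each component of the link. This preserves flatness on $F$, and it is an ordinary gauge transformation on $A^\circ$. Choose $h$ to make the set $E$ of errors of $g^h$ in $A$ as small as possible. Every error is in $E_0$ or has an endpoint in $H_0$. So $E$ is $\zeta_T^4$-sparse, and vertices outside $H_0$ have $E$-degree at most $\zeta_Tn$.

Choose $i<T$ so that at most $2|E|/T$ errors have an endpoint with $E$-degree in $(\zeta_{i+1}n,\zeta_in]$. Let $H\subset H_0$ be the set of vertices with $E$-degree above $\zeta_in$. Let $E_H$ be the set of errors with an endpoint in $H$, and let $E'=E\setminus E_H$. Let $E''\subset E'$ be the set of errors whose endpoints both have $E$-degree at most $\zeta_{i+1}n$. Then
\[
\zeta_in|H|\le2|E|,\qquad|E'\setminus E''|\le2\kappa|E|.
\]
Take $H\cup E'$ as the nodes, and let $J$ be the set of squares of $F$ that are joining with parameter $\zeta_{i+1}$. We bound $|J|$ in two ways.

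A flat square that meets $E''$ contains a second error, so it is joining. By (i),
\[
|J|+V\ge(1+\beta)|E''|.
\]
Next let $y\in H$. In each component of its link, sort the outgoing edges by their value under $g^h$. By minimality, no value is more frequent than $1$, so every other value is taken on at most half of the component. By (ii), at least $\alpha\deg_E(y)/2$ squares of $F$ at $y$ have different values on their two edges at $y$. If such a square is flat, then one of its far edges is an error, so it is joining. A square has four vertices, and therefore
\[
|J|+V\ge\alpha|E_H|/8.
\]

Averaging the two bounds with weights $1-\beta/4$ and $\beta/4$ gives $|J|+V\ge|E''|+12\kappa(|E''|+|E_H|)$. For large $n$ it follows that
\[
|J|+V-|E'|-|H|\ge6\kappa|E|.
\]
We also have $|E'|+\zeta_in|H|\le3|E|$. If $V<3\kappa|E|$, then \eqref{eq:knot} holds for $(J,H,E')$ with $\lambda=\zeta_i$. Both sides are additive, so it holds for some connected component. That component is a knot, which is a contradiction.
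\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:correct}]
We begin at the original densities. Let $t$ be the depth of the rule. Let $F_0$ consist of the squares deleted in Lemma \ref{lem:knot} for all $i<T$, and the squares of $\omega_{12}[\cL]$ that contain an edge whose $t$-neighborhood has an edge of degree above $\log n$. Then $\E|F_0|=o(N)$. Take $(A,F)$ from Lemma \ref{lem:prune}. By conjugating the construction with a random permutation of the coordinates, we may assume that $\Pr[e\in G\setminus A^\circ]\le C\epsilon$ for every edge $e$.

Fix a spread measure $\nu$, and let $a=\E\nu(G)$. By Markov's inequality and Lemma \ref{lem:sample}, there is a constant $C_1$ such that $\nu(A^\circ)\ge a-C_1\epsilon$ with probability at least $1/2$. Let $\mathcal C$ be the following event.
\begin{quote}
For every $\zeta$-admissible $(E_0,H_0)$, and every connection $g$ that is flat on $\omega_{12}[\cL]$ and whose errors in $G$ lie in $E_0$, there is an $h$, equal to $1$ outside $H_0$, with $\nu\{e\in G:g^h(e)=1\}\ge a-2C_1\epsilon$.
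\end{quote}
This event is increasing in $(\omega_1,\omega_2)$, because $G$ is.

Suppose that $\nu(A^\circ)\ge a-C_1\epsilon$, and delete any $n^{3/2}$ or fewer squares. Then $G$ shrinks to some $G'$. By the degree bound, $|A\setminus G'|\le n^{3/2}(\log n)^{O(t)}$. Given a connection $g$ as in $\mathcal C$ for the new configuration, reset it to $1$ on $A\setminus G'$. Its errors in $A$ now lie in $E_0$, and it is flat on all but $n^{3/2}(\log n)^{O(t)}$ squares of $F$. By Lemma \ref{lem:few}, for a suitable $h$ the original $g$ satisfies $g^h=1$ on all but $o(n^2)$ edges of $A^\circ\cap G'$. Since $\nu$ is spread, the new configuration lies in $\mathcal C$.

Now multiply the densities by $1+s$. By Lemma \ref{lem:GP}, $\mathcal C$ holds w.o.p. If $s$ is small in terms of $t$ and $\epsilon$, then $\E\nu(G)$ grows by at most $\epsilon$, and by Lemma \ref{lem:sample} w.o.p.\ $\nu(G)\le a+2\epsilon$. Thus w.o.p., for every $g,E_0,H_0$ as above there is an $h_\nu$, equal to $1$ outside $H_0$, such that the set $E_\nu$ of errors of $g^{h_\nu}$ in $G$ satisfies
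\begin{equation}\label{eq:nu}
\nu(E_\nu)\le C\epsilon .
\end{equation}

For each edge $e_0$ near $\cL$, let $e$ be its translate by two random steps, and run a random walk of four steps from each endpoint of $e$. Let $\nu$ be the average of the laws of these nine edges. It is spread. W.o.p., \eqref{eq:nu} holds for all these $e^{O(n)}$ measures, and the poor vertices are strongly $\epsilon$-sparse.

It remains to find a single gauge transformation that serves every $e_0$. Let $g$ be as in the proposition, let $E_0$ be its set of errors in $G$, and take $H_0$ from Lemma \ref{lem:sparse}(c). Let $h(y)$ be a most frequent holonomy among the walks of four steps from $y$ that stay in $G$.

Fix $e_0$ and its measure $\nu$. A walk in $G\setminus E_\nu$ from $y$ that ends outside $H_0$ has holonomy $h_\nu(y)$. A random walk of four steps ends in $H_0$ with probability at most $\zeta^4\le\mu_1/5$. So $h(y)=h_\nu(y)$, unless $y$ is poor or the walk from $y$ meets $E_\nu$ with probability more than $\mu_1/5$. By \eqref{eq:nu} and Markov's inequality, $e$ is an error of $g^h$ in $G$ with probability at most $C\epsilon$. This is at most $\eta$ when $\epsilon$ is small.
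\end{proof}

\section{Moving the droplet}\label{sec:move}

We now use the densities of Proposition \ref{prop:correct}, and assume that all squares of $\omega_{12}$ are open in $X$. For $x\in\Z^n$, let $G_x\subset\cL+x$ be the result of applying the rule in the box $x+[0,M]^n$.

\begin{definition}
A site $x$ is \emph{occupied} if there is a section whose errors in $G_x$ are strongly $\eta$-sparse.
\end{definition}

Split the coordinates into $\lfloor n/d\rfloor$ \emph{groups} of size $d$, ignoring the remainder. Let $v_1,\dots,v_m$ be the vectors $\ee_j-\ee_{j'}$ with $j<j'$ in the same group. Put $k=\binom d2$ and $r=m-k^2$.

\begin{proposition}\label{prop:move}
Let $d$ be large and $\eta$ small, and choose $G$ and $s$ as in Proposition \ref{prop:correct}. There is an $(M+3)$-dependent set $P$, determined by $\omega_1$ and $\omega_2$, such that each site is w.o.p.\ outside $P$, and the set of occupied sites is $r$-closed off $P$.
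\end{proposition}

The reason for this choice of vectors is as follows. If $y_{j'}=y_j+1$, then $y+\ee_j-\ee_{j'}$ is a permutation of $y$, so it has the same type. We call $\ee_j-\ee_{j'}$ a \emph{swap} at $y$. Two random steps from a vertex of $\cL$ form a swap with probability at least $1/C$.

\begin{lemma}\label{lem:agree}
Suppose the poor edges are strongly $\eta$-sparse, with $\eta$ small. Let $\cL'$ be obtained from $\cL$ by fixing at most four coordinates, and let $\phi$ be a function on its vertices. If the edges of $G\cap\cL'$ on which $\phi$ changes are strongly $4\eta$-sparse, then $\phi$ is constant outside a strongly $C\eta$-sparse set.
\end{lemma}

\begin{proof}
Let $B$ be the set of all edges of $\cL'$ on which $\phi$ changes. If $e\in B$, then $\phi$ also changes on one of the other three edges of each square of $\cL'$ that contains $e$. Apply Lemma \ref{lem:sparse}(a) to the edges of $B$ that are not poor. It shows that $B$ is strongly $C\eta$-sparse.

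Only swaps of free coordinates are used below. For every swap $b$ at $y$, there is a path in $\cL'$ of length at most $C$ from $y$ to $y+b$. The two steps of $b$ have classes $\pm\ee_i$ for some $i$. Since $S$ is connected, we can walk, using other coordinates, to a type at which one of these classes is available. We make that step, then the other, and then undo the walk. Swaps generate all rearrangements of the free coordinates, so $\cL'$ is connected.

Let $b$ be a uniformly random swap at $y$. Given a path of length at most $C$ from $y$ to $y'$ in $\cL'$, its translate by $b$ lies in $\cL'$ and avoids $B$ with probability at least $1-C\eta$. Hence
\begin{equation}\label{eq:swap}
\Pr[\phi(y+b)\ne\phi(y'+b)]\le C\eta .
\end{equation}
For independent swaps $b,b'$, it follows that $\phi(y+b)=\phi(y+b+b')=\phi(y+b')$ with probability at least $1-C\eta$. So $\phi(y+b)$ takes one value $\bar\phi(y)$ with probability at least $1-C\eta$. By \eqref{eq:swap}, $\bar\phi$ agrees at adjacent vertices, and is therefore constant.

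Suppose $\phi(y)\ne\bar\phi$. Then for at least half of the swaps $b$, every path in $\cL'$ from $y$ to $y+b$ meets $B$. Consider the random path that takes a uniform number of at most $C$ random steps, then two more, and then undoes the first ones. Its law is translation invariant, and started from $y$ it meets $B$ with probability at least $1/C$. By Lemma \ref{lem:sparse}(a), the set of such $y$ is strongly $C\eta$-sparse.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:move}]
Declare $0\notin P$ if the conclusion of Proposition \ref{prop:correct} holds and the following sets are strongly $\eta$-sparse:
\begin{itemize}
\item the poor edges;
\item for each $j\ne j'$, the edges of $\cL$ along which $y_{j'}=y_j+1$ and that lie in exactly one of $G$ and $G_{\ee_{j'}-\ee_j}$.
\end{itemize}
Define $P$ elsewhere by translation. Consider an edge of $\cL$ along which $y_{j'}=y_j+1$. With probability $1-O(1/n)$, its $t$-neighborhood does not use the directions $j$ and $j'$. In that case the two rules see the same labeled hypergraph. So by Lemmas \ref{lem:sample} and \ref{lem:poor}, w.o.p.\ $0\notin P$.

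Suppose that $0\notin P$, and that $v_i$ or $-v_i$ is occupied for at least $r$ indices $i$. Then all but $k^2$ groups are \emph{complete}, meaning that this holds for all their vectors. A \emph{chart} is a triple $\chi=(j,j',l)$, where $j,j'$ lie in a complete group, $\ee_{j'}-\ee_j$ is occupied, and $0\le l<M$. It is a chart \emph{at} $y$ if $y_j=l$ and $y_{j'}=l+1$. Let $\cL_\chi$ be the part of $\cL$ where this holds. The occupied site provides a section $s_\chi$ whose errors in $G\cap\cL_\chi$ are strongly $2\eta$-sparse.

For charts $\chi,\chi'$ from different groups, write $s_\chi(y)=\phi(y)s_{\chi'}(y)$, with $\phi(y)$ in the deck group. The function $\phi$ does not change along an edge that is an error for neither section. By Lemma \ref{lem:agree}, it equals a constant $\phi_{\chi\chi'}$ on $\cL_\chi\cap\cL_{\chi'}$, outside a strongly $C\eta$-sparse set.

For three charts from distinct groups, the common part contains a vertex and almost all its swaps, so it is not covered by the three exceptional sets. Hence $\phi_{\chi\chi'}\phi_{\chi'\chi''}=\phi_{\chi\chi''}$. The constants thus form a cocycle on the join, over the complete groups, of their sets of charts. A join of three or more nonempty discrete sets is simply connected. So after applying a deck transformation to each $s_\chi$, we may assume that every $\phi_{\chi\chi'}$ is $1$.

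Fix an order on the charts. Define a section $s^*$ by $s^*(y)=s_\chi(y)$, where $\chi$ is the first chart at $y$, and arbitrarily if there is none. We estimate its errors. Fix an edge $(y_0,y_0')$, and let $e=(y,y')$ be its translate by four random steps $\xi_1,\dots,\xi_4$. With probability $1-o(1)$, the steps lie in distinct complete groups, none of which contains the direction of $e$ or the first chart at $y_0$ or $y_0'$. Assume this, and assume $e\in G$. Let $\chi_i$ be the first chart at $y_0+\xi_i$ in the group of $\xi_i$, if there is one. Then $e\in\cL_{\chi_i}$.

The chart $\chi_1$ usually exists. To see this, take two steps in one complete group that have the same sign, move their coordinates to the same value, and each leave the group's coordinates in $\{0,\dots,M\}$. The two resulting points differ by a swap, so one of them has a chart in this group. Hence at most $2(M+1)$ of the $2d$ steps in a group can give $e\in G$ and no $\chi_1$.

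Suppose $\chi_1$ exists. The first chart at $y$ is one of $\chi_1,\dots,\chi_4$ or the first chart at $y_0$, and similarly for $y'$. So $e$ is not an error of $s^*$, unless it is an error of $s_{\chi_1}$, or $s_{\chi_1}$ disagrees at $y$ or $y'$ with one of the other candidates. Any two candidates are determined by two of the steps, and the other two steps are still free. By strong sparsity, each of these events has probability at most $C\eta$.

The errors of $s^*$ in $G$ are therefore $\bigl(C\eta+(M+1)/d+o(1)\bigr)$-sparse, where $C$ does not depend on $d$. For large $d$ and small $\eta$ they are $\eta_0$-sparse. By the conclusion of Proposition \ref{prop:correct}, $0$ is occupied.
\end{proof}

\section{Above the threshold}\label{sec:final}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:hom}, it remains to prove the lower bound for contractibility in (ii). Fix $c>c_*$, the cycle $\gamma$, and $\delta>0$. Choose $c_1\in(c_*,c)$, and put $u=(c-c_1)/2$. Choose $M$ so large that $\gamma$ fits in a cube of side $M$, that $c_1M/(M+1)>c_*$, and that $c'=cM/(M+1)$ satisfies $\theta(c')>\theta(c)-\delta$.

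Let $x_0=3/4$ and $x_{i+1}=1-e^{-c'x_i^3}$. The function $-\log(1-x)/x^3$ first decreases and then increases on $(0,1)$, and it is less than $c_*$ at $3/4$. Hence $x_i\uparrow\theta(c')$. Fix $t_0$ with $x_{t_0}>\theta(c)-\delta$, and apply Proposition \ref{prop:droplet} with $L_0=t_0+\ell+1$. Then take $d$, a small $\eta$, and $G$ and $s$ as in Proposition \ref{prop:move}, with $(1+s)(c_1+u)<c$.

Write the set $\omega$ of open squares as the union of $\omega_1$, $\omega_2$ and $r$ further independent sets of positive density. Let $Z_i$ be the set of sites $x$ such that every square of $x+[0,M]^n$ lies in the $i$th of these. Each $Z_i$ is a seed process. Its sites are occupied, because the $2$-skeleton of a box is simply connected. By Proposition \ref{prop:move} and Theorem \ref{thm:boot},
\[
\Pr[0\text{ is occupied}]\ge1-K^ne^{-\Omega(n^{3/2})}\to1 .
\]

On this event, fix a section whose set $E$ of errors in $G$ is strongly $\eta$-sparse. Otherwise put $E=\emptyset$. Two random steps keep an edge of $\cL$ in $\cL$ with probability at least $1/C$, and $W$ is symmetric. So $|E|\le C\eta N$. The size of a $t_0$-neighborhood has bounded second moment. By Cauchy--Schwarz, the expected number of edges whose $t_0$-neighborhood in $\omega$ meets $E$ is therefore at most $C'\sqrt\eta\,N$, where $C'$ does not depend on $\eta$.

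Put $G^{(0)}=G$. Let $G^{(i+1)}$ be the set of edges that lie in a square of $\omega[\cL]$ whose other three edges are in $G^{(i)}$. A flat square cannot contain exactly one error. So an edge of $G^{(t_0)}$ whose $t_0$-neighborhood avoids $E$ is not an error.

Each $G^{(i)}$ is a local increasing function of the squares. On the limiting tree, a child edge is thus in $G^{(i)}$ whenever it would be so in its own subtree, and these subtrees are independent. By induction, $\Pr[e\in G^{(i)}]\ge x_i-o(1)$ whenever the type of $e$ lies in $[-L_0+i,L_0-i]^M$.

Translate $\gamma$ so that it lies in $[0,M]^n$ and passes through a vertex of type $0$. Then apply a uniformly random permutation of the coordinates. This does not change the probability that $\gamma$ is contractible, and it makes each edge of $\gamma$ uniform within its type. The $\ell$ edges have asymptotically independent neighborhoods. So with probability at least
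\[
x_{t_0}^\ell-CC'\ell\sqrt\eta-o(1),
\]
the origin is occupied, all edges of $\gamma$ lie in $G^{(t_0)}$, and their $t_0$-neighborhoods avoid $E$. Then $\gamma$ contains no error, so it is contractible. Letting $\eta\to0$ and then $\delta\to0$ completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACCFR} M.~Aizenman, J.~T. Chayes, L.~Chayes, J.~Fr\"ohlich and L.~Russo, On a sharp transition from area law to perimeter law in a system of random surfaces, \emph{Comm. Math. Phys.} 92 (1983), 19--69.

\bibitem{AF} M.~Aizenman and J.~Fr\"ohlich, Topological anomalies in the $n$ dependence of the $n$-states Potts lattice gauge theory, \emph{Nuclear Phys. B} 235 (1984), 1--18.

\bibitem{AL} M.~Aizenman and J.~L. Lebowitz, Metastability effects in bootstrap percolation, \emph{J. Phys. A} 21 (1988).

\bibitem{AS} V.~Anantharam and J.~Salez, The densest subgraph problem in sparse random graphs, \emph{Ann. Appl. Probab.} 26 (2016).

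\bibitem{ACGM} P.~Ayre, A.~Coja-Oghlan, P.~Gao and N.~M\"uller, The satisfiability threshold for random linear equations, \emph{Combinatorica} 40 (2020).

\bibitem{BHK} E.~Babson, C.~Hoffman and M.~Kahle, The fundamental group of random 2-complexes, \emph{J. Amer. Math. Soc.} 24 (2011).

\bibitem{BLS} C.~Bordenave, M.~Lelarge and J.~Salez, Matchings on infinite graphs, \emph{Probab. Theory Related Fields} 157 (2013). Numbering as in arXiv:1102.0712.

\bibitem{DSt} I.~Dinur and D.~Steurer, Direct product testing, \emph{Proc. 29th IEEE Conference on Computational Complexity}, 2014.

\bibitem{DKS} P.~Duncan, M.~Kahle and B.~Schweinhart, Homological percolation on a torus: plaquettes and permutohedra, arXiv:2011.11903.

\bibitem{DS} P.~Duncan and B.~Schweinhart, Topological phases in the plaquette random-cluster model and Potts lattice gauge theory, \emph{Comm. Math. Phys.} 406 (2025), 145.

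\bibitem{Gordon} D.~M. Gordon, Percolation in high dimensions, \emph{J. London Math. Soc.} 44 (1991).

\bibitem{GH} J.~Gravner and A.~E. Holroyd, Polluted bootstrap percolation with threshold two in all dimensions, \emph{Probab. Theory Related Fields} 175 (2019).

\bibitem{GM} J.~Gravner and E.~McDonald, Bootstrap percolation in a polluted environment, \emph{J. Stat. Phys.} 87 (1997).

\bibitem{GP} G.~R. Grimmett and M.~S.~T. Piza, Decay of correlations in random-cluster models, \emph{Comm. Math. Phys.} 189 (1997).

\bibitem{Hajek} B.~Hajek, Performance of global load balancing by local adjustment, \emph{IEEE Trans. Inform. Theory} 36 (1990).

\bibitem{KPR} M.~Kahle, E.~Paquette and \'E.~Rold\'an, Topology of random 2-dimensional cubical complexes, \emph{Forum Math. Sigma} 9 (2021), arXiv:2001.07812.

\bibitem{Kesten} H.~Kesten, Asymptotics in high dimensions for percolation, in \emph{Disorder in Physical Systems}, Oxford Univ. Press, 1990.

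\bibitem{KRU} S.~Kudekar, T.~Richardson and R.~Urbanke, Threshold saturation via spatial coupling: why convolutional LDPC ensembles perform so well over the BEC, \emph{IEEE Trans. Inform. Theory} 57 (2011).

\bibitem{LM} N.~Linial and R.~Meshulam, Homological connectivity of random 2-complexes, \emph{Combinatorica} 26 (2006).

\bibitem{LP} N.~Linial and Y.~Peled, On the phase transition in random simplicial complexes, \emph{Ann. of Math.} 184 (2016).

\bibitem{LuP} Z.~Luria and Y.~Peled, On simple connectivity of random 2-complexes, arXiv:1806.03351.

\bibitem{Morris} R.~Morris, Bootstrap percolation, and other automata, \emph{European J. Combin.} 66 (2017).

\bibitem{Sch} R.~H. Schonmann, On the behavior of some cellular automata related to bootstrap percolation, \emph{Ann. Probab.} 20 (1992).

\bibitem{SS} M.~Sipser and D.~A. Spielman, Expander codes, \emph{IEEE Trans. Inform. Theory} 42 (1996).

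\end{thebibliography}

\end{document}
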